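# The multifractal spectrum of the Anderson model on a finite Cayley tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the eigenvectors of the Anderson model on a ball of the regular tree, at energies where the infinite tree has extended states. We determine the moments of their amplitude at every vertex, up to constant factors. The resulting exponents are nonlinear in the order of the moment and affine in the distance to the centre. The fractal dimension at the centre lies strictly between 0 and 1, however weak the disorder. This proves the multifractality predicted by Tikhonov and Mirlin and by Sonner, Tikhonov and Mirlin. The proof adapts the spinal method of Aïdékon, Hu and Zindy for killed branching random walks.

## 1. Introduction

Fix an integer $K\ge2$, and let $\mathbb T_n$ be the ball of radius $n$ around a vertex $o$ of the $(K+1)$-regular tree. This *Cayley tree* has $N\asymp K^n$ vertices. Write $|x|$ for the distance from $x$ to $o$. The Anderson Hamiltonian on $\mathbb T_n$ is
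$$H_n\varphi(x)=\sum_{y\in\mathbb T_n,\ y\sim x}\varphi(y)+V_x\varphi(x),$$
where the $V_x$ are i.i.d. and have a density. Its eigenvalues $E_j$ are almost surely simple. Let $\varphi_j$ be the normalized eigenvectors.

Fix an energy $E$. For $q>0$, let $I_q(x)$ be the density at $E$ of the measure
$$\mathbf E\sum_j|\varphi_j(x)|^{2q}\,\delta_{E_j}.$$
We always use the version of this density given by (4.1). For $q>1$, eigenvectors spread evenly over the tree would give $I_q\asymp N^{1-q}$, and eigenvectors localized near $x$ would give $I_q\asymp1$.

Whether trees support an intermediate behaviour has been much debated in physics [11, 15, 16, 17]. For the Cayley tree, travelling wave arguments, sigma model computations and numerics lead to the following picture.

**Conjecture** (Tikhonov and Mirlin [21]; Sonner, Tikhonov and Mirlin [19]). *In at least a large part of the delocalized phase:*

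(i) *(Centre). There is $D\in(0,1)$ such that $I_q(o)=N^{-D(q-1)+o(1)}$ for $q\ge1$.*

(ii) *(From the centre to the leaves). If $|x|\sim\theta n$, then $I_q(x)=N^{-\tau_q(\theta)+o(1)}$, where $\tau_q(\theta)$ is nonlinear in $q$ and affine in $\theta$.*

Most rigorous work concerns the infinite tree. Klein [14] proved that it has absolutely continuous spectrum at weak disorder. Aizenman and Warzel [8] and Drogin and Smart [12] enlarged the range of energies, and Aggarwal and Lopatto [3], following Bapst [10], established mobility edges for large $K$. On large regular expanders with few short cycles, Anantharaman and Sabri [9] proved quantum ergodicity at weak disorder.

For the Cayley tree itself, the closest work is that of Aizenman and Warzel [7]. They proved Poisson eigenvalue statistics, using an upper bound on the decay of the Green function that does not identify the exponents above. Intermediate phases have been established in two other models: the $\mathbb H^{2|2}$ sigma model on a tree, by Poudevigne and Wildemann [18], and the Rosenzweig–Porter ensemble, by von Soosten and Warzel [20]. The analysis in [18] rests on a branching random walk with independent increments, which the Anderson model does not provide. We know of no earlier proof of (i) or (ii).

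We prove both statements for every $K\geq 2$ and throughout the delocalized phase. We also find the logarithmic corrections.

Write $\langle t\rangle=(1+t^2)^{1/2}$ and $\iota(t)=-1/t$. Let $\rho$ be the density of $\omega_x:=E-V_x$. We assume throughout that
$$\rho(t)\le C\langle t\rangle^{-2}\ \text{ on }\mathbb R,\qquad \rho\ge c>0\ \text{ on some open interval }J\subset(-2\sqrt K,2\sqrt K).\tag{1.1}$$
For uniform, Gaussian or Cauchy potentials of any strength, this holds at every $E$ in the interior of the spectrum of the infinite tree. For large $q$ we also need
$$\mathbf E|V_o|^k<\infty\quad\text{for all }k.\tag{1.2}$$

The exponents are defined through the real recursion of Abou-Chacra, Anderson and Thouless [1]. For a probability measure $m$ on $\mathbb R$, let $\Phi m$ be the law of $\iota(\omega+X^{(1)}+\dots+X^{(K)})$. Here the variables are independent, $\omega$ has density $\rho$, and each $X^{(i)}$ has law $m$. Let $\kappa$ be the standard Cauchy law.

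**Proposition 1.** *The map $\Phi$ has a unique fixed point $\mu$, and $c\kappa\le\mu\le C\kappa$. For every $m$ and $k\ge2$,*
$$\Big|\frac{d\Phi^km}{d\mu}-1\Big|\le Ce^{-ck}.$$

Let $g=\rho*\mu^{*(K-1)}$. For $0\le s<1$, define an operator on bounded functions by
$$L_sf(x)=\int e^{s\xi(x,u)}f(\iota(x+u))\,g(u)\,du,\qquad \xi(x,u)=\log\frac{\langle x\rangle^2}{\langle x+u\rangle^2}.$$
This is a form of the transfer operator of [1, 3, 10]. Let $\lambda(s)$ be its spectral radius, and put $\psi(s)=\log(K\lambda(s))$.

**Proposition 2.** (i) *The function $\psi$ extends analytically to $[0,1]$. It satisfies $\psi''>0$, $\psi(0)=\log K$ and $\psi(s)=\psi(1-s)$.*

(ii) *We have $\psi'(0)<-\log K$.*

(iii) *Suppose that the Green function at the root of the infinite $K$-ary tree almost surely has a finite limit at $E+i0$, and that this limit is nonreal with positive probability. Then*
$$K\lambda(1/2)>1.\tag{1.3}$$

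Condition (1.3) is the delocalization criterion of [1]. By (iii), it holds at almost every energy satisfying (1.1) in the essential support of the absolutely continuous spectrum.

By (i) and (ii), the function $s\psi'(s)-\psi(s)$ is increasing, negative at $0$ and positive at $1$. So there is a unique $\beta\in(0,1)$ with $\psi(\beta)=\beta\psi'(\beta)$. Put
$$v=\psi'(\beta)=\min_{0<s\le1}\frac{\psi(s)}s,\qquad D=\frac v{\log K}.$$
Since $\beta<1$, we have $v<\psi(1)=\log K$. Under (1.3), $\psi$ is positive, so that $0<D<1$.

Set $\phi(p)=pv$ for $p\le\beta$, and $\phi(p)=\psi(p)$ for $\beta\le p\le1$. The function $\phi+\log\lambda$ is strictly convex on $[0,1]$. It vanishes at $0$ with slope $v+\psi'(0)<0$, and it equals $\log K$ at $1$. Let $p_*$ be its unique zero in $(0,1)$.

We call $q>0$ *admissible* if (1.2) holds or if $q\le1+\delta_0$. Here $\delta_0>0$ is a constant depending on $K$ and $\rho$, fixed in Section 7.3.

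**Theorem 1** (Multifractal spectrum). *Assume (1.3). If $q$ is admissible and $|x|/n\to\theta\in[0,1]$, then*
$$I_q(x)=N^{-(1-\theta)\tau_q(0)-\theta\tau_q(1)+o(1)},$$
*where*
$$\tau_q(0)=\begin{cases}D(q-1),&q\ge1-\beta,\\[2pt]-\dfrac{\psi(q)}{\log K},&q\le1-\beta,\end{cases}\qquad
\tau_q(1)=\begin{cases}0,&q\ge1-p_*,\\[2pt]\tau_q(0)-\dfrac{\log\lambda(q)}{\log K},&q\le1-p_*.\end{cases}$$

Theorem 1 follows from a sharper statement. Define
$$\ell_n=\frac3{2\beta}\log(1+n),\qquad\mathcal N_n=e^{vn-\ell_n},\qquad M_n(p)=\begin{cases}\mathcal N_n^{\,p},&p\le\beta,\\ e^{n\psi(p)},&\beta<p<1.\end{cases}$$

**Theorem 2** (Order of the moments). *Assume (1.3). Let $q$ be admissible and put $p=1-q$. If $p\notin\{\beta,p_*\}$, then, uniformly in large $n$ and $x\in\mathbb T_n$,*
$$I_q(x)\asymp\begin{cases}M_{n-|x|}(p),&p<p_*,\\ \lambda(p)^{|x|}M_n(p),&p\geq p_*.\end{cases}$$
*If $p\in\{\beta,p_*\}$, the same holds up to a factor $n^{O(1)}$.*

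**Remark 1.** At the centre, for admissible $q>1-\beta$, the proof gives
$$I_q(o)\asymp\big(N^D(\log N)^{-3/(2\beta)}\big)^{1-q}.$$
Equivalently, $\delta_o$ is shared among about $N^D(\log N)^{-3/(2\beta)}$ eigenvectors per unit of energy.

**Remark 2.** The sigma models of [18, 21] have a second transition, beyond which $D=1$. The Anderson model on $\mathbb T_n$ has none. We do not identify the multiplicative constants in Theorem 2, nor the power of $n$ at the two exceptional values of $p$.

The main step concerns the rooted $K$-ary tree $\mathcal T_n$ with generations $0,\dots,n$ and root $\varnothing$. For $u\in\mathcal T_n$, let $X_u$ be the diagonal Green function at $u$ of the subtree rooted at $u$, evaluated at the real energy $E$. Put $W_u=\partial_EX_u/\langle X_u\rangle^2$. The Schur complement formula gives, with sums over the children $w$ of $u$,
$$X_u=\iota\Big(\omega_u+\sum_wX_w\Big),\qquad W_u=\frac{1+\sum_w\langle X_w\rangle^2W_w}{\langle\omega_u+\sum_wX_w\rangle^2}.\tag{1.4}$$
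Write $(X_n,W_n)$ for the pair at the root. We shall see that $W_n$ is a weighted total progeny of a branching walk.

**Theorem 3** (Moments of the weighted progeny). *Assume (1.3). If $1-p$ is admissible and $p\ne\beta$, then $\mathbf E[W_n^p]\asymp M_n(p)$ for $n\ge0$. Moreover,*
$$c\,\mathcal N_n^\beta\le\mathbf E[W_n^\beta]\le Ce^{\beta vn}.$$

The method comes from the work of Aïdékon, Hu and Zindy [4] on the total progeny of a killed branching random walk. They attribute a large progeny to one lineage that reaches a high level. They express the probability of reaching that level as a first moment, corrected by the reciprocal of the weight carried by the relatives of that lineage. They then control the relatives by keeping only *good* lineages, whose brothers make small jumps compared with the distance to the level. We follow this scheme, with barriers of the kind used for the extremal position in [2, 5, 13].

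The theorems of those papers do not apply here. Our displacements are dependent, and each is a function of the whole subtree below it. Proposition 1 and a reversal of the spine overcome this difficulty.

The paper is arranged as follows.

- Section 2 describes the argument informally.
- Section 3 introduces the Markov chain attached to $L_s$.
- Section 4 deduces Theorems 1 and 2 from Theorem 3.
- Section 5 states two estimates for Markov random walks.
- Section 6 gives the spinal decomposition.
- Sections 7 and 8 prove Theorem 3.
- Section 9 proves Propositions 1 and 2 and the estimates of Section 5.

Positive constants $c,C$ may change from line to line. They may depend on $K$, $\rho$ and fixed exponents, but never on $n$ or on a vertex. We write $a\asymp b$ for $cb\le a\le Cb$, also for measures, and $\mathbf Q[Y;A]$ for the $\mathbf Q$-expectation of $Y1_A$.

## 2. Heuristics for Theorems 2 and 3

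Nothing in this section is used in the proofs.

For a normalized eigenvector, $\varphi(x)^{-2}=\sum_y\varphi(y)^2/\varphi(x)^2$. As $y$ moves away from $x$, the logarithm of the summand behaves like a branching random walk with logarithmic generating function $\psi$.

Because $\beta<1$, the sum is carried by the highest particles. Their position at generation $n$ is $vn-\ell_n+O(1)$, which explains $\mathcal N_n$. An excess height $y$ has probability about $e^{-\beta y}$. Moments of order $p<\beta$ are therefore typical. Moments of order $p>\beta$ come from one exceptional lineage of speed $\psi'(p)>v$.

Now let $x$ be at distance $d$ from the boundary. A path from $x$ can take $k$ steps towards the centre and then enter a subtree of height about $d+k$. Such paths contribute $\lambda(p)^kM_{d+k}(p)$ to the $p$th moment. The best choice is $k=0$ when $p<p_*$, and $k=|x|$ when $p>p_*$.

## 3. The transfer operator and its Markov chain

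A variable of the form $\iota(\omega+Y)$, with $Y$ real and independent of $\omega$, has density at most $\|\rho\|_\infty x^{-2}$. Consider the sum of $\omega$ and at most $K$ independent variables of this form. Its density is bounded, and it can equal $t$ only if one summand has modulus at least $|t|/(K+1)$. Hence
$$\text{such a sum, and its image under }\iota,\text{ have laws at most }C\kappa.\tag{3.1}$$

Let $\mu_n=\Phi^{n+1}\delta_0$ be the law of $X_n$, and let $g_n=\rho*\mu_n^{*(K-1)}$. By (3.1) and Proposition 1, we have $g(u)\asymp\langle u\rangle^{-2}$. Moreover, for some $k_0$,
$$\begin{aligned}\mu_n&\le C\kappa,& g_n&\le(1+Ce^{-cn})g&&(n\ge0),\\ \mu_n&\ge c\kappa,& g_n&\ge(1-\tfrac12e^{-cn})g&&(n\ge k_0).\end{aligned}\tag{3.2}$$
So replacing any number of densities $g_n$ with distinct indices by $g$ costs a bounded factor. For lower bounds the indices must be at least $k_0$.

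The function $e^{\xi(x,u)}$ is the Jacobian of $x\mapsto\iota(x+u)$ with respect to $\kappa$. It satisfies
$$e^{|\xi(x,u)|}\le2\langle u\rangle^2,\qquad\sup_x\int e^{\xi(x,u)}\kappa(du)<\infty.\tag{3.3}$$
Under $\mathbb P_x$, let $U_1,U_2,\dots$ be i.i.d. with density $g$, and set
$$\eta_0=x,\qquad\eta_i=\iota(\eta_{i-1}+U_i),\qquad\Xi_n=\sum_{i=1}^n\xi(\eta_{i-1},U_i).$$
Then $L_s^nf(x)=\mathbb E_x[e^{s\Xi_n}f(\eta_n)]$. A subscript $\kappa$ means that $\eta_0$ has law $\kappa$.

**Lemma 1.** *Let $0\le s<1$.*

(i) *Uniformly in $x$, $L_s^3(x,\cdot)\asymp\kappa$.*

(ii) *The number $\lambda(s)$ is a simple eigenvalue, with an eigenfunction $h_s\asymp1$. The rest of the spectrum lies in a smaller disc. Both $\lambda$ and $h$ extend holomorphically to a complex neighbourhood of $s$.*

(iii) *The reversal $(\eta_i)_{i\le n}\mapsto(1/\eta_{n-i})_{i\le n}$ reverses the order of the $U_i$. It also reverses the increments of $\Xi$ and changes their sign. It maps $e^{s\Xi_n}\mathbb P_\kappa$ to $e^{(1-s)\Xi_n}\mathbb P_\kappa$.*

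*Proof.* (i) With $t=\iota(y)$, the kernel of $L_s$ with respect to $\kappa$ is
$$k(x,y)\asymp\langle x\rangle^{2s}\langle t\rangle^{2-2s}\langle t-x\rangle^{-2}.$$
It is bounded when $|x|\le1$ or $|y|\ge1$. By (3.3), its integral in either variable is bounded. Splitting the intermediate variable at modulus $1$ gives $L_s^2\le C\kappa$, and hence the upper bound.

Restricting to $|t-x|\le2$ gives
$$\int_{|y|\le1}k(x,y)\kappa(dy)\ge c,\qquad\int_{|x|\ge1}k(x,y)\kappa(dx)\ge c.$$
Also $k\ge c$ on $\{|x|\le1\le|y|\}$. These three estimates give the lower bound.

(ii) The spectral gap follows from (i) by the Perron–Frobenius theorem for uniformly positive kernels. By (3.3), $L_s$ is holomorphic in operator norm on $-1/4<\operatorname{Re}s<1$. Analytic perturbation theory gives the rest.

(iii) We have $1/\eta_{i-1}=\iota(1/\eta_i+U_i)$ and $\xi(1/\eta_i,U_i)=-\xi(\eta_{i-1},U_i)$. Given the $U_i$, the Jacobian formula reads $\kappa(d\eta_n)=e^{\Xi_n}\kappa(d\eta_0)$. Finally, $\kappa$ is invariant under $x\mapsto1/x$. ∎

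Define $\mathbf Q_x^{(s)}$ by the density
$$\lambda(s)^{-n}e^{s\Xi_n}h_s(\eta_n)/h_s(x)\tag{3.4}$$
with respect to $\mathbb P_x$ on the first $n$ steps. Under this law, $(\eta_n)$ is a uniformly ergodic Markov chain. By (3.3) and Hölder's inequality, for small $\delta>0$,
$$\sup_x\mathbf Q_x^{(s)}\big[\langle U_1\rangle^{\delta}e^{\delta|\Xi_1|}\big]<\infty.\tag{3.5}$$

Let $b_s=\partial_s\log h_s$, which is bounded. The density (3.4) has mean one. Differentiating this identity in $s$ shows that
$$\Xi_n-n\psi'(s)+b_s(\eta_n)\ \text{ is a }\mathbf Q_x^{(s)}\text{-martingale.}\tag{3.6}$$
A second differentiation shows that $\psi''(s)$ is the stationary variance of its increments.

## 4. From the weighted progeny to the eigenvectors: Proofs of Theorems 1 and 2

We assume Theorem 3 in this section. Fix $x\in\mathbb T_n$, and write $r=|x|$ and $d=n-r$. Root $\mathbb T_n$ at $x$. For $y\ne x$, define $(X_y,W_y)$ by (1.4) with this orientation. Put
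$$\Sigma=\sum_{y\sim x}X_y,\qquad\mathcal Z=1+\partial_E\Sigma=1+\sum_{y\sim x}\langle X_y\rangle^2W_y.$$

The Green function at $x$ is $(V_x-E-\Sigma(E))^{-1}$. The eigenvalues with $\varphi_j(x)\ne0$ are therefore the solutions of $V_x=E+\Sigma(E)$, and at such a solution $\varphi_j(x)^2=1/\mathcal Z$. Integrate over $V_x$, changing variables between consecutive poles of $\Sigma$. The Jacobian is $\mathcal Z$, so
$$I_q(x)=\mathbf E\big[\rho(-\Sigma)\,\mathcal Z^{p}\big],\qquad p=1-q.\tag{4.1}$$

For $y\sim x$, averaging over the other neighbours gives
$$\mathbf E[\rho(-\Sigma)\mid X_y,W_y]=\tilde g(-X_y),\tag{4.2}$$
where $\tilde g$ is a probability density. By (3.1), $\tilde g(t)\le C\langle t\rangle^{-2}$.

**Upper bounds.** If $p\le0$, we use $\mathcal Z\ge1$ and, when $d\geq1$, $\mathcal Z\ge W_y$ for a neighbour $y$ farther from $o$. Theorem 3 gives $I_q(x)\le CM_d(p)$.

Let $0<p<1$ with $p\ne\beta$. By subadditivity and (4.2),
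$$I_q(x)\le C+C\sum_{y\sim x}\mathbf E[W_y^p].$$
The neighbours farther from $o$ contribute at most $CM_d(p)$.

Let $x=x_0,x_1,\dots,x_r=o$ be the path to the centre. The subtrees hanging from $x_k$ off this path are copies of $\mathcal T_{d+k-1}$. Iterating (1.4) gives
$$W_{x_1}=\sum_{k=1}^rR_k\prod_{l=1}^{k-1}e^{\xi(X_{x_{l+1}},\tilde U_l)}.$$
Here $R_k$ is the part of $W_{x_k}$ that comes from the constant $1$ and from the hanging subtrees. The variable $\tilde U_l$ is the sum of $\omega_{x_l}$ and of the $X$-values of the subtrees hanging from $x_l$.

By (3.1), (3.3) and Theorem 3, $\mathbf E[R_k^p]\le CM_{d+k}(p)$. The $\tilde U_l$ with $l<k$ are independent of each other and of $(R_k,X_{x_k})$, and have densities $g_{d+l-1}$. By (3.2) and Lemma 1,
$$I_q(x)\le C\sum_{k=0}^r\lambda(p)^kM_{d+k}(p).\tag{4.3}$$
The summands have exponential rate $\phi(p)+\log\lambda(p)$. So the sum is of the order of its first term if $p<p_*$, and of its last term if $p>p_*$. When $p\in\{\beta,p_*\}$, the same argument loses at most a power of $n$.

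**Lower bounds.** Let $0\le p<1$, and consider the measures $\sigma_y(dz)=\mathbf E[W_y^p;X_y\in dz]$. Keeping one child $w$ of $y$ in (1.4) gives $\sigma_y\ge\sigma_w\tilde L_p$. Here $\tilde L_p$ is defined like $L_p$, with $g$ replaced by the density of $\omega_y+\sum_{w'\ne w}X_{w'}$. We use three facts.

1. If the subtree of $y$ is a copy of $\mathcal T_k$ with $k\ge k_0+3$, then $\sigma_y\ge cM_k(p)\kappa$. This follows from Theorem 3, (3.2) and Lemma 1(i).
2. We always have $\kappa\tilde L_p\ge c\kappa$. Indeed, by (3.1) we may restrict $u$ to a fixed bounded interval of probability at least $1/2$, on which both the weight and the Jacobian are of order one.
3. If $\sigma_y\ge a\kappa$ for some $y\sim x$, then $I_q(x)\ge ca$, by (4.2).

Start from a copy of $\mathcal T_{n-1}$ attached to $o$ and not containing $x$. Transport its measure along the path to $x$. By Lemma 1 and fact 2, $\kappa L_p^k\ge c\lambda(p)^k\kappa$ for all $k$. At most $k_0$ steps are not covered by the lower bound in (3.2), and fact 2 handles those. Hence, for large $n$,
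$$I_q(x)\ge c\lambda(p)^rM_n(p).\tag{4.4}$$
In particular, $I_1(x)\asymp1$.

For large $d$, facts 1 and 3 applied to a neighbour farther from $o$ give $I_q(x)\ge cM_d(p)$. For bounded $d$, this bound follows from $I_q(x)\ge I_1(x)$.

It remains to treat $p<0$. By (4.3) with a small positive exponent, $\mathcal Z\le C\mathcal N_d$ with probability at least $1/2$ under $\rho(-\Sigma)\mathbf P/I_1(x)$. Thus $I_q(x)\ge c\mathcal N_d^{\,p}$.

This proves Theorem 2. Taking logarithms and using $\lambda(p)=\lambda(1-p)$ gives Theorem 1. ∎

## 5. Markov random walks

Write $\mathbf Q_x=\mathbf Q_x^{(1-\beta)}$ and
$$S_n=-\Xi_n-vn.$$
This walk is centred, because $\psi'(1-\beta)=-v$. Put $f(i)=\frac3\beta\log(1+i)$. The next two lemmas are proved in Section 9.

**Lemma 2.** *For all $x,z\in\mathbb R$, $a,b\ge0$ and $n\ge0$,*
$$\mathbf Q_x\Big(\max_{i\le n/4}S_i\le a,\ \max_{i\le n/4}\big(S_{n-i}-S_n-f(i)\big)\le b,\ S_n\in[z,z+1]\Big)\le\frac{C(1+a)(1+b)^2}{(1+n)^{3/2}}.$$

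Given $a,L>0$ and an integer $j$, define
$$Z_i=a-S_i-\ell_j1_{\{i>j/2\}},\qquad A_j=\Big\{\min_{i\le j}Z_i\ge0,\ Z_j\le L\Big\},$$
$$\mathcal R_j=1+\sum_{i=1}^j\langle U_i\rangle^2e^{-\beta Z_{i-1}/2}.$$
Thus $Z_i$ is the distance to a killing barrier. A bound on $\mathcal R_j$ plays the role of the goodness condition of [4].

**Lemma 3.** *There exist $a,L,\Lambda,c>0$ such that, for all large $j$,*
$$\mathbf Q_\kappa(A_j,\ \mathcal R_j\le\Lambda)\ge cj^{-3/2}.$$

## 6. Spinal decomposition

For $u\in\mathcal T_n$, let $|u|$ be its generation and $u_0=\varnothing,u_1,\dots,u_{|u|}=u$ its ancestors. For $u\ne\varnothing$, let $U_u$ be the sum of $\omega$ at the parent of $u$ and of the $X$-values of the brothers of $u$. Define
$$\mathcal V(u)=\sum_{i=1}^{|u|}\xi(X_{u_i},U_{u_i}),\qquad S(u)=\mathcal V(u)-v|u|.$$

Iterating (1.4) gives
$$W_n=\sum_{u\in\mathcal T_n}\frac{X_u^2}{\langle X_u\rangle^2}\,e^{\mathcal V(u)}.$$
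The terms of $u$ and of its parent add up to exactly $e^{\mathcal V(u)}$. Therefore
$$\max_{u\ne\varnothing}e^{\mathcal V(u)}\le W_n\le\sum_ue^{\mathcal V(u)}.\tag{6.1}$$

The computation in Lemma 1(iii) shows that $\eta_i=1/X_{u_i}$ satisfies $\eta_i=\iota(\eta_{i-1}+U_{u_i})$, and that $\mathcal V(u_i)=-\Xi_i$. So $S(u_i)=S_i$, and the whole ancestral path is a function of
$$\mathbf u=(1/X_\varnothing,U_{u_1},\dots,U_u).$$

**Lemma 4** (Many-to-one). *Let $0<p<1$, $j\le n$ and $F\ge0$. Then*
$$\mathbf E\sum_{|u|=j}e^{p\mathcal V(u)}F(\mathbf u)\le Ce^{j\psi(p)}\,\mathbf Q_\kappa^{(1-p)}[F(\eta_0,U_1,\dots,U_j)].\tag{6.2}$$
*The reverse inequality holds, with $c$ in place of $C$, if $j\le n-k_0$. If $n\ge k_0$, then for almost every $x$,*
$$\mathbf E\Big[\sum_{|u|=j}F(\mathbf u)\,\Big|\,1/X_\varnothing=x\Big]\le C\,\mathbf Q_x[e^{-\beta S_j}F].\tag{6.3}$$

*Proof.* The variables $X_u,U_{u_1},\dots,U_{u_j}$ depend on disjoint sets of potentials. They are therefore independent, with laws $\mu_{n-j},g_{n-1},\dots,g_{n-j}$. By (3.2), we may replace these laws by $\kappa,g,\dots,g$.

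Since $\kappa(d\eta_j)=e^{\Xi_j}\kappa(d\eta_0)$, the law of $\mathbf u$ then becomes $e^{\Xi_j}\mathbb P_\kappa$. Multiplying by $K^je^{-p\Xi_j}$ and using (3.4) gives (6.2) and its converse. For (6.3), take $p=\beta$, and use $\psi(\beta)=\beta v$ and $\mu_n\asymp\kappa$. ∎

Now fix $u$ with $|u|=j=n-k_0$, and let $\mathcal G_u=\sigma(\mathbf u)$. Let $w$ be a brother of $u_i$. The vector $\mathbf u$ depends on the subtree of $w$ only through $X_w$. So, given $\mathcal G_u$ and $X_w$, this subtree is a copy of $\mathcal T_{n-i}$ conditioned on its root value, and (6.3) applies to it.

Given $\mathcal G_u$, the variable $X_w$ has density
$$x\mapsto\mu_{n-i}(x)\,\tilde g(U_{u_i}-x)/g_{n-i}(U_{u_i}),$$
where $\tilde g$ is the density of $U_{u_i}-X_w$. By (3.2) and the definition of $\xi$,
$$e^{S(w)}\le\langle X_w\rangle^2e^{S(u_{i-1})},\qquad\mathbf E[\langle X_w\rangle^2\mid\mathcal G_u]\le C\langle U_{u_i}\rangle^2.\tag{6.4}$$
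Write $u'\succeq w$ if $u'$ lies in the subtree of $w$. Combining (6.3) and (6.4), we get
$$\mathbf E\Big[\sum_{u'\succeq w,\ |u'|=j}e^{\beta S(u')}\,\Big|\,\mathcal G_u\Big]\le C\langle U_{u_i}\rangle^2e^{\beta S(u_{i-1})}.\tag{6.5}$$

## 7. Proof of Theorem 3: The case $p<\beta$

### 7.1. The upper tail

We claim that, for $1\le j\le n$ and $y\ge0$,
$$\mathbf P\Big(\sum_{|u|=j}e^{S(u)}>e^{y-\ell_j}\Big)\le C(1+y)e^{-\beta y}.\tag{7.1}$$
Kill the particles that exceed the barrier
$$B(k)=y+\min\{0,f(j-k)-\ell_j\},\qquad0\le k\le j.$$
We have $B(0)=y$, $B(j)=y-\ell_j$ and $0\le B(k-i)-B(k)\le f(i)$.

Let $\tau$ be the first $k$ with $S_k>B(k)$. By Lemma 4, the probability that some particle is killed is at most
$$C\sum_{k\le j}\mathbf Q_\kappa[e^{-\beta S_k};\tau=k].$$
The indices with $B(k)=y$ contribute at most $Ce^{-\beta y}$ in total.

If $B(k)<y$, then $k\ge j/2$. Split $S_k-B(k)$ into unit intervals and apply Lemma 2 with $a=y$ and $b=0$. The term of index $k$ is at most
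$$C(1+y)j^{-3/2}e^{-\beta B(k)}\le C(1+y)e^{-\beta y}(1+j-k)^{-3},$$
which is summable in $k$.

For the surviving particles, Lemmas 4 and 2 give
$$\mathbf E\sum_{|u|=j,\ u\text{ survives}}e^{S(u)-B(j)}\le Ce^{-\beta B(j)}\sum_{b\ge0}e^{-(1-\beta)b}\frac{(1+y)(1+b)^2}{j^{3/2}}.$$
The series converges because $\beta<1$, so the right side is at most $C(1+y)e^{-\beta y}$. Markov's inequality proves (7.1).

For $0<p<\beta$, we deduce from (6.1), (7.1) and $v>0$ that
$$\mathbf E[W_n^p]\le C\sum_{j\le n}\mathcal N_j^{\,p}\le C\mathcal N_n^{\,p}.\tag{7.2}$$

### 7.2. Reaching the level $vn-\ell_n$

Let $j=n-k_0$ be large, and take $a,L,\Lambda$ from Lemma 3. Let $\mathcal A$ be the set of vertices of generation $j$ whose ancestral path lies in $A_j$. We first show that
$$\mathbf E[\#\mathcal A\mid\mathcal G_u]\le C\mathcal R_j(\mathbf u)\quad\text{on }\{u\in\mathcal A\}.\tag{7.3}$$

Let $w$ be a brother of $u_i$. Every $u'\in\mathcal A$ satisfies $e^{\beta(S(u')+\ell_j)}\asymp1$. If $i-1>j/2$, then by (6.5) the subtree of $w$ contributes at most $C\langle U_{u_i}\rangle^2e^{-\beta Z_{i-1}}$.

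If $i-1\le j/2$, condition also on $X_w$, and apply (6.3) and Lemma 2 to the remaining $j-i$ steps. The last quarter of these steps lies after time $j/2$, so we may take $b=L$. The contribution is at most
$$Ce^{\beta(S(w)+\ell_j)}\big(1+a-S(w)\big)\,j^{-3/2}\,1_{\{S(w)\le a\}}\le Ce^{\beta S(w)/2}.$$
By (6.4), its mean given $\mathcal G_u$ is at most $C\langle U_{u_i}\rangle^2e^{-\beta Z_{i-1}/2}$. Summing over $w$ and $i$ proves (7.3).

Conditional Jensen's inequality and Lemmas 4 and 3 now give
$$\mathbf P(\mathcal A\ne\emptyset)=\mathbf E\sum_{u\in\mathcal A}\frac1{\#\mathcal A}\ge c\,\mathbf Q_\kappa\big[e^{-\beta S_j}\mathcal R_j^{-1};A_j\big]\ge c.$$
By (6.1), it follows that
$$\mathbf P(W_n>c\mathcal N_n)\ge c.\tag{7.4}$$
Since $W_n>0$, this extends to all $n$.

The lower bound of Theorem 3 follows from (7.4) when $0<p\le\beta$. When $p<0$, it follows from (7.2) and Markov's inequality.

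### 7.3. The lower tail

Let $F(t)=\sup_n\mathbf P(W_n\le t\mathcal N_n)$. By (1.4),
$$W_\varnothing\ge\Big\langle\omega_\varnothing+\sum_wX_w\Big\rangle^{-2}\max\big(1,\max_wW_w\big).$$
The $W_w$ are independent, and $\mathcal N_{n+1}\le e^v\mathcal N_n$. With (3.1), this gives
$$F(t)\le CR^{-1/2}+F(Rt)^2,\qquad1\le R\le1/t.$$
Hence $F(0+)\le F(0+)^2$, and (7.4) forces $F(0+)=0$.

Taking $R=t^{-1/4}$ gives $F(t)\le Ct^{1/8}+F(t^{3/4})^2$. Choose $t_1<1$ with $F(t_1)\le1/4$ and $Ct_1^{1/16}\le1/4$. Then choose $\delta\in(0,1/16]$ with $t_1^{4\delta/3}\ge1/2$. The bound $F(t)\le t^\delta/2$ holds on $[t_1^{4/3},t_1]$, and the recursion propagates it to $(0,t_1]$. With $\delta_0=\delta/2$, we obtain
$$\mathbf E[W_n^p]\le C\mathcal N_n^{\,p}\qquad\text{for }-\delta_0\le p<0.$$

Now assume (1.2). Call a child $w$ of $u$ *heavy* if
$$\max_{w'}\langle X_{w'}\rangle\le(K+2)\langle\omega_u\rangle\langle X_w\rangle,$$
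where the maximum is over the children of $u$. For a heavy child, (1.4) gives $W_u\ge c\langle\omega_u\rangle^{-4}W_w$. Three observations apply:

- A child that maximizes $|X_w|$ is heavy.
- If all children satisfy $|X_w|\le1$, then all are heavy.
- If $|X_u|\ge1$, then $|\omega_u+\sum_wX_w|\le1$, so the child with the second largest $|X_w|$ is also heavy.

For $n\ge2$, it follows that two distinct grandchildren of the root are heavy children of heavy children. Each of them satisfies $W_w\le\Omega W_\varnothing$, where $\Omega=C\max_{|u|\le1}\langle\omega_u\rangle^8$ has all moments. For $n\le1$, we have $W_n\ge1/\Omega$.

Distinguish whether $e^{2v}\Omega\le t^{-1/4}$, and take a union bound over pairs of grandchildren. For every $k$, this gives
$$F(t)\le C_kt^k+K^4F(t^{3/4})^2.$$
A bound $F(t)=O(t^\alpha)$ thus improves to $O(t^{3\alpha/2})$. Iterating, we obtain the upper bound of Theorem 3 for every $p<0$. ∎

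## 8. Proof of Theorem 3: The case $p\ge\beta$

By (6.1), subadditivity, Lemma 4 and $\psi(p)>0$,
$$\mathbf E[W_n^p]\le C\sum_{j\le n}e^{j\psi(p)}\le Ce^{n\psi(p)}.$$
Only the lower bound for $\beta<p<1$ remains.

Let $j=n-k_0\geq1$. For $|u|=j$, put
$$\Re(u)=\sum_{|u'|=j}e^{\beta(S(u')-S(u))}.$$
The numbers $1/\Re(u)$ add up to one, so (6.1) gives
$$W_n^p\ge\sum_{|u|=j}\frac{e^{p\mathcal V(u)}}{\Re(u)}.$$
By (6.5),
$$\mathbf E[\Re(u)\mid\mathcal G_u]\le1+C\sum_{i=1}^j\langle U_{u_i}\rangle^2e^{\beta(S(u_{i-1})-S(u))}.$$

Apply conditional Jensen's inequality and Lemma 4, and then reverse the spine by Lemma 1(iii). We obtain
$$\mathbf E[W_n^p]\ge ce^{j\psi(p)}\,\mathbf Q_\kappa^{(p)}\Big[\Big(1+\sum_{k\ge1}\langle U_k\rangle^2e^{-\beta(\Xi_k-vk)}\Big)^{-1}\Big].$$
Under $\mathbf Q_\kappa^{(p)}$, (3.5) and (3.6) give $\Xi_k/k\to\psi'(p)>v$ and $\log\langle U_k\rangle=o(k)$ almost surely. The series therefore converges, and the last expectation is a positive constant. ∎

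## 9. Proofs of the technical results

Let $\mathbb H$ be the upper half-plane. For $z\in\mathbb H$, let $\kappa_z$ be the Cauchy law with centre $\operatorname{Re}z$ and width $\operatorname{Im}z$. For real $z$, let $\kappa_z=\delta_z$. A probability measure $\nu$ on $\mathbb H\cup\mathbb R$ is a *lift* of $m$ if $\int\kappa_z\,\nu(dz)=m$.

We have $\kappa_z*\kappa_w=\kappa_{z+w}$, and $\iota$ maps $\kappa_z$ to $\kappa_{\iota(z)}$. Hence, if $\Gamma_1,\dots,\Gamma_K$ are i.i.d. and their law lifts $m$, then the law of $\iota(\omega+\sum_i\Gamma_i)$ lifts $\Phi m$. This is the Cauchy projection used in [12]; see also [17].

### 9.1. Proof of Proposition 1

Write $m_k=\Phi^km$. By (3.1), $m_k\le C\kappa$ for $k\ge2$.

**Step 1: a uniform lower bound.** For $\omega\in J$, write $\omega=-2\sqrt K\cos\vartheta$ with $0<\vartheta<\pi$. Parametrize $\mathbb R\cup\{\infty\}$ by
$$\sqrt K\,x=\frac{\sin\alpha}{\sin(\alpha+\vartheta)},\qquad\alpha=\alpha(x,\vartheta)\in[0,\pi).$$
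The map $\gamma_\omega(x)=\iota(\omega+Kx)$ becomes $\alpha\mapsto\alpha+\vartheta$ modulo $\pi$.

For fixed $x$, the angle $\alpha(x,\vartheta)$ is continuous in $\vartheta$. Apply the intermediate value theorem to $k\vartheta+\alpha(x,\vartheta)-\alpha(x',\vartheta)$. It gives an integer $k_1$ such that, for all real $x,x'$, we have $\gamma_\omega^{k_1}(x)=x'$ for some $\omega\in J$.

If $x\in\operatorname{supp}m$, then $\gamma_\omega^{k_1}(x)\in\operatorname{supp}m_{k_1}$ for all but finitely many $\omega\in J$. So $m_{k_1}$ has full support, whatever $m$ is. The map $\Phi$ is weakly continuous, and $\{m\le C\kappa\}$ is weakly compact. Thus, for $k\ge k_1+2$, each open interval has $m_k$-mass bounded below, uniformly in $k$ and $m$.

It follows that $\rho*m_k^{*K}$ is uniformly bounded below on each bounded set. Hence $m_{k+1}\ge c\kappa$ on $\{|x|\ge1\}$. By tightness of the other summands, $\rho*m_{k+1}^{*K}(t)\ge c\langle t\rangle^{-2}$ for large $|t|$, and so for all $t$. We conclude that
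$$m_k\in\mathcal C:=\{m':c\kappa\le m'\le C\kappa\}\qquad\text{for }k\ge k_2:=k_1+4.\tag{9.1}$$

**Step 2: a monotone seminorm.** Define
$$T_mF(x)=K\,\mathbf E\,F\big(\iota(x+\omega+X^{(2)}+\dots+X^{(K)})\big),\qquad X^{(i)}\sim m.$$
This is the adjoint of the derivative of $\Phi$ at $m$.

Extend bounded real functions $F$ harmonically to $\mathbb H$. Put $F^\#(z)=\operatorname{Im}z\,|\nabla F(z)|$ on $\mathbb H$, and $F^\#=0$ on $\mathbb R$. Then $F^\#\le C\operatorname{osc}F$ and $(F\circ\iota)^\#=F^\#\circ\iota$. Set
$$\|F\|_m=\sup\Big\{\int F^\#d\nu:\ \nu\text{ is a lift of }m\Big\}.$$
With $\tilde F=F\circ\iota$, define for $z\in\mathbb H$
$$\Delta_F(z)=\operatorname{Im}z\,\Big(\int|\nabla\tilde F(z+t)|\rho(t)\,dt-\Big|\int\nabla\tilde F(z+t)\rho(t)\,dt\Big|\Big)\geq0,$$
and put $\Delta_F=0$ on $\mathbb R$.

Let $\nu$ lift $m$, let the $\Gamma_i$ be i.i.d. with law $\nu$, and put $\zeta=\sum_i\Gamma_i$. For $z\in\mathbb H$,
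$$T_mF(z)=K\,\mathbf E\,\tilde F(z+\omega+\Gamma_2+\dots+\Gamma_K).$$
Differentiate in $z$ and put $z=\Gamma_1$. By symmetry, the factor $K\operatorname{Im}\Gamma_1$ may then be replaced by $\operatorname{Im}\zeta$. This gives
$$\int(T_mF)^\#d\nu\le\mathbf E\Big[\operatorname{Im}\zeta\,\Big|\int\nabla\tilde F(\zeta+t)\rho(t)\,dt\Big|;\ \zeta\in\mathbb H\Big]\le\|F\|_{\Phi m}-\mathbf E\,\Delta_F(\zeta).\tag{9.2}$$

If $F$ is continuous and nonconstant, then $\Delta_F>0$ on $\mathbb H$. Indeed, suppose that $\Delta_F(z)=0$. Then the holomorphic function $\partial_z\tilde F$ has constant argument on $z+J$, wherever it is nonzero. For some $\alpha$, the function $\operatorname{Im}(e^{i\alpha}\partial_z\tilde F)$ therefore vanishes on the whole horizontal line through $z$. It is bounded and harmonic above that line, so it vanishes there. Hence $\partial_z\tilde F$ is constant. Since it tends to $0$ at $i\infty$, $F$ is constant.

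**Step 3: decay of the derivative.** Consider an orbit $(m_k)_{k\ge0}$ contained in $\mathcal C$. Take a measurable $F_n$ with $|F_n|\le1$, and put
$$F_k=T_{m_k}F_{k+1},\qquad N_k=\|F_k\|_{m_k}.$$
We claim that $\operatorname{osc}F_0\to0$ as $n\to\infty$, uniformly in the orbit and in $F_n$. By (9.2), $N_0\le N_1\le\dots\le N_n\le C$.

Let $\mathcal F$ be the uniform closure of $\{T_mT_{m'}F:m,m'\in\mathcal C,\ |F|\le1\}$. Convolution with $\rho$ makes both $T_{m'}F$ and $T_mT_{m'}F$ equicontinuous on $\mathbb R$. Also $T_mT_{m'}F(x)\to K\,T_{m'}F(0)$ uniformly as $|x|\to\infty$. So $\mathcal F$ is compact in $C(\mathbb R\cup\{\infty\})$.

Let $B\subset\mathbb H$ be a closed disc around $i$. By compactness,
$$\operatorname{osc}F\le\tfrac12+C\max_BF^\#\qquad\text{for }F\in\mathcal F.$$
For $m\in\mathcal C$ and $z\in B$, the measure $c\delta_z+(m-c\kappa_z)$ is a lift of $m$ if $c$ is small. Thus $\max_BF^\#\le C\|F\|_m$. By homogeneity,
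$$\operatorname{osc}F_k\le\tfrac12\operatorname{osc}F_{k+2}+CN_k.\tag{9.3}$$
In particular, the oscillations are bounded. Up to additive constants, the $F_k$ with $k\le n-2$ therefore lie in the fixed compact set $C\mathcal F$.

Suppose that $N_k\ge\varepsilon$ and $k\le n-3$. On $C\mathcal F$, the functions $F^\#$ tend uniformly to zero at $\mathbb R\cup\{\infty\}$. So every lift that nearly attains $N_k$ gives mass at least $c\varepsilon$ to a compact set $B_\varepsilon\subset\mathbb H$. Also $\operatorname{osc}F_{k+1}\ge c\varepsilon$.

The function $(F,z)\mapsto\Delta_F(z)$ is continuous, and it is positive for nonconstant $F$. By compactness, (9.2) gives $N_{k+1}\ge N_k+c_\varepsilon$ with $c_\varepsilon>0$. Since $N_n\le C$, there is $n_\varepsilon$ such that $N_k<\varepsilon$ for all $k\le n-n_\varepsilon$. Together with (9.3), this proves the claim.

**Step 4: conclusion.** Differentiate $\Phi^{n+k_2}$ along the segment between two probability measures. The first $k_2$ steps cost a factor $K^{k_2}$, and by (9.1), Step 3 applies to the others. For large $n$, the map $\Phi^{n+k_2}$ is thus a strict contraction in total variation.

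So $\Phi$ has a unique fixed point $\mu$, which lies in $\mathcal C$. The density $\epsilon_k$ of $m_k-\mu$ satisfies $\|\epsilon_k\|_1\le Ce^{-ck}$.

Finally, $\epsilon_{k+1}(x)=x^{-2}(r_k*\epsilon_k)(-1/x)$, where
$$r_k=\sum_{a+b=K-1}\rho*m_k^{*a}*\mu^{*b}\le C\langle\cdot\rangle^{-2}.$$
One application gives $|\epsilon_{k+1}(x)|\le C\|\epsilon_k\|_1x^{-2}$ and $\|\epsilon_{k+1}\|_1\le K\|\epsilon_k\|_1$. In a second application, split the convolution at $t$ according to which argument exceeds $|t|/2$ in modulus. This gives $|\epsilon_{k+2}(x)|\le C\|\epsilon_k\|_1\langle x\rangle^{-2}$, as required. ∎

### 9.2. Proof of Proposition 2

(i) Analyticity and symmetry follow from Lemma 1. Since $L_0$ is a Markov operator, $\psi(0)=\log K$. The increments of the martingale (3.6) do not vanish identically, because $\xi$ is unbounded and $b_s$ is bounded. Thus $\psi''>0$.

(ii) We adapt the Jensen argument of Aizenman, Sims and Warzel [6]. The stationary law of $L_0$ is $\mu$, so
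$$\psi'(0)=\int\log\frac{\langle x\rangle^2}{\langle1/x\rangle^2}\,\mu(dx)=\int\log x^2\,\mu(dx).$$

Start from $\Gamma_0=i$. Define $\Gamma_{n+1}=\iota(\omega+\zeta_n)$, where $\zeta_n$ is a sum of $K$ independent copies $\Gamma_n^{(l)}$ of $\Gamma_n$. The law of $\Gamma_n$ lifts $\Phi^n\kappa$, and $\log|z|=\int\log|t|\,\kappa_z(dt)$. By Proposition 1,
$$\mathbf E\log|\Gamma_n|^2\to\psi'(0),\qquad\sup_n\mathbf E\big|\log|\Gamma_n|\big|<\infty.$$

Put $Y_n=\operatorname{Im}\Gamma_n$, so that $Y_{n+1}=|\Gamma_{n+1}|^2\sum_lY_n^{(l)}$. By induction $\log Y_n$ is integrable, and
$$\mathbf E\log Y_{n+1}-\mathbf E\log Y_n=\mathbf E\log|\Gamma_{n+1}|^2+\log K+d_n.\tag{9.4}$$
Here $d_n\ge0$ is the expected logarithm of the ratio of the arithmetic and geometric means of the $Y_n^{(l)}$.

Suppose that $d_n+d_{n+1}\to0$ along a subsequence. Then $Y_n$ and $Y_{n+1}$, divided by their medians, tend to $1$ in probability. So $|\omega+\zeta_n|^2/t_n\to1$ in probability for some deterministic $t_n$. These are bounded, because $\log|\Gamma_{n+1}|$ is tight. However, given $\zeta_n$, the probability that $|\omega+\zeta_n|^2$ falls in an interval of length $\varepsilon$ is at most $C\sqrt\varepsilon$. This is a contradiction.

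Thus $\liminf(d_n+d_{n+1})>0$. Since $\mathbf E\log Y_n\le C$, averaging (9.4) over $n$ gives $\psi'(0)+\log K<0$.

(iii) The boundary value $\Gamma$ has the law of $\iota(\omega+\zeta)$, where $\zeta$ is a sum of $K$ independent copies $\Gamma_l$. The probability that $\Gamma$ is real equals its own $K$th power, so it is zero. By Proposition 1, the law of $\Gamma$ lifts $\mu$.

Define the positive bounded function
$$F(z)=\int\Big(\frac{d\kappa_z}{d\kappa}\Big)^{1/2}h_{1/2}\,d\kappa,\qquad z\in\mathbb H.$$
The Jacobian formula gives $\int F(\iota(z+u))g(u)\,du=\lambda(1/2)F(z)$.

Write $F(\iota(z))=(\operatorname{Im}z)^{1/2}G(z)$. The function $G$ is a positive mixture of the functions $|z-t|^{-1}$ with $t\in\mathbb R$. So it is subharmonic, and it is bounded on each half-plane $\{\operatorname{Im}z\ge y\}$ with $y>0$. Its mean can therefore only increase when $\Gamma_2,\dots,\Gamma_K$ are replaced by real variables of law $\mu$.

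Let $U$ be independent with density $g$. By strict subadditivity of the square root,
$$\mathbf EF(\Gamma)<K\,\mathbf E\big[(\operatorname{Im}\Gamma_1)^{1/2}G(\omega+\zeta)\big]\le K\,\mathbf E\big[(\operatorname{Im}\Gamma_1)^{1/2}G(\Gamma_1+U)\big]=K\lambda(1/2)\,\mathbf EF(\Gamma).$$
This proves (1.3). ∎

### 9.3. Proof of Lemma 2

We work with any $s\in(0,1)$. In this subsection, write $\mathbf Q_x=\mathbf Q_x^{(s)}$ and $S_n=n\psi'(s)-\Xi_n$. Put
$$\Theta(t)=e^{it\psi'(s)}\frac{\lambda(s-it)}{\lambda(s)},\qquad e_t=\frac{h_{s-it}}{h_s},\qquad\sigma^2=\psi''(s).$$
For $|t|\le t_0$ with $t_0$ small, Lemma 1 gives
$$\mathbf Q_x[e^{itS_1}e_t(\eta_1)]=\Theta(t)e_t(x),\qquad\Theta(t)=e^{-\sigma^2t^2/2+O(|t|^3)},\qquad e_t=1+O(|t|).\tag{9.5}$$
It also gives $\mathbf Q_x[e^{itS_n}]=\Theta(t)^n(1+O(|t|))+O(e^{-cn})$, uniformly in $x$. So the central limit theorem holds uniformly in $x$. By Esseen's concentration inequality,
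$$\sup_{x,z}\mathbf Q_x(S_n\in[z,z+1])\le Cn^{-1/2}.\tag{9.6}$$

**Step 1: a flat barrier.** Let $\tau$ be the first time that $Z_i:=a-S_i$ is negative. We show that
$$\mathbf Q_x(\tau>n)\le C(1+a)n^{-1/2}.\tag{9.7}$$
From a state with $Z_i\le z$, the walk is killed within $C(1+z)^2$ steps with probability at least $c$, by the central limit theorem. The expected time spent in $[0,z]$ before $\tau$ is therefore at most $C(1+z)^2$. By (3.5),
$$\mathbf Q_x[|Z_\tau|;\tau<\infty]\le C\,\mathbf Q_x\Big[\sum_{i<\tau}e^{-cZ_i}\Big]\le C.$$
Optional stopping in (3.6) now gives $\mathbf Q_x[Z_n;\tau>n]\le C(1+a)$.

Split $\{\tau>n\}$ according to whether $Z_n\le\varepsilon\sqrt n$. In the first case use (9.6) on the second half of the path, and in the second use Markov's inequality. For small fixed $\varepsilon$ and large $n$,
$$\mathbf Q_x(\tau>n)\le\tfrac12\mathbf Q_x(\tau>\lfloor n/2\rfloor)+C(1+a)n^{-1/2}.$$
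Induction gives (9.7).

**Step 2: separating the two ends.** Let $E_1$ and $E_2$ be events depending on the first and the last $\lfloor n/4\rfloor$ increments, respectively. Lemma 1(i), at parameters $s\pm\delta$, gives for every integer $k$
$$\mathbf Q_x(S_3\in[k,k+1],\ \eta_3\in dy)\le Ce^{-\delta|k|}\kappa(dy).$$
Apply this to the three steps after time $\lfloor n/2\rfloor$. For each $k$, it replaces the rest of the path by an independent path of law $\mathbf Q_\kappa$. Now apply (9.6) between times $\lfloor n/4\rfloor$ and $\lfloor n/2\rfloor$, and sum over $k$. For large $n$,
$$\mathbf Q_x(E_1,\ E_2,\ S_n\in[z,z+1])\le Cn^{-1/2}\,\mathbf Q_x(E_1)\,\mathbf Q_\kappa(E_2),\tag{9.8}$$
where on the right $E_2$ is read at the end of the independent path.

By Lemma 1(iii), the law of that path seen from its endpoint is comparable to the law of the centred walk with parameter $1-s$. So (9.7) bounds both factors. This proves the lemma with $f$ replaced by $0$, for every $s$.

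**Step 3: a logarithmic barrier.** On $\{S_i\le b+f(i)\text{ for all }i\le n\}$, let $k$ be a time at which $S$ is maximal. Then $0\le S_k\le b+f(k)$. Split this range into unit intervals, use Step 2 before time $k$, and use (9.7) after it. The probability of the event is at most
$$C\sum_{k\le n}\frac{(1+b+f(k))^2}{(1+k)^{3/2}(1+n-k)^{1/2}}\le C(1+b)^2n^{-1/2}.$$
Using this bound for $E_2$ in (9.8) completes the proof. ∎

### 9.4. Proof of Lemma 3

We return to $s=1-\beta$ and to the process $Z_i$ of Section 5.

**Step 1: a lower bound on $\mathbf Q_\kappa(A_j)$.** Let $\chi$ be smooth, supported in $[-t_0,t_0]$, and equal to $1$ near $0$. For $k\geq1$, define
$$G_k(x,z)=\operatorname{Re}\int it\,\chi(t)\,\Theta(t)^ke_t(x)\,e^{-itz}\,dt.$$
By (9.5), $\mathbf Q_x[G_k(\eta_1,z-S_1)]=G_{k+1}(x,z)$. Since $\int(t^2+kt^4)e^{-ckt^2}dt\le Ck^{-3/2}$, we also have
$$G_k(x,z)=k^{-3/2}\big(c_0\,z\,e^{-z^2/(2\sigma^2k)}+O(1)\big),\qquad c_0=\sqrt{2\pi}\,\sigma^{-3},\tag{9.9}$$
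uniformly in $x$ and $z$. For fixed $k$, $G_k(x,z)$ decays faster than any power of $|z|$, uniformly in $x$.

Fix $a\geq1$ and an integer $l\geq1$. Until they are chosen, the constants $C$ do not depend on them. Let $\tau$ be the first time that $Z_i<0$, and put $Y_i=G_{j+l-i}(\eta_i,Z_i)$.

This process is a martingale, except at the single step where the barrier drops. By (9.9), its drift at that step is at most $C(1+\ell_j)j^{-3/2}$ in modulus. By (9.7), the walk survives until that step with probability $O(j^{-1/2})$. Hence, as $j\to\infty$,
$$\mathbf Q_\kappa[Y_j;\tau>j]\ge(c_0a-C-o(1))j^{-3/2}-\mathbf Q_\kappa[|Y_\tau|;\tau\le j].\tag{9.10}$$

For $k\le j/2$ or $k>3j/4$, Lemma 2 at time $k-1$ and (3.5) give
$$\mathbf Q_\kappa[e^{c|Z_k|};\tau=k]\le Cak^{-3/2}.\tag{9.11}$$
Also $|Y_k|\le C(1+|Z_k|)(j+l-k)^{-3/2}$. We split the last term of (9.10) into three parts.

- On $\{\tau\le j/2\}$, distinguish whether $|Z_\tau|\le\sqrt a$, and use (9.11) if not. The contribution is at most $C\sqrt a\,j^{-3/2}$.
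- On $\{j/2<\tau\le3j/4\}$, we have $|Z_\tau|\le\ell_j+\max_{i\le j}|S_i-S_{i-1}|$, which has $L^2$ norm $O(\log j)$. By (9.7) and the Cauchy–Schwarz inequality, the contribution is $o(j^{-3/2})$.
- On $\{3j/4<\tau\le j\}$, (9.11) gives at most $Ca\,l^{-1/2}j^{-3/2}$.

Choose $l$ large, and then $a$ large. For all large $j$, we obtain
$$\mathbf Q_\kappa[G_l(\eta_j,Z_j);\tau>j]\ge2j^{-3/2}.$$
By Lemma 2 and the decay of $G_l$, the event $\{Z_j>L\}$ contributes at most $j^{-3/2}$ if $L$ is large. Since $G_l$ is bounded,
$$\mathbf Q_\kappa(A_j)\ge cj^{-3/2}.\tag{9.12}$$

**Step 2: most paths are good.** As in [4], we use a moment of small order $\delta$. Put
$$w_i=\mathbf Q_\kappa\big[\langle U_i\rangle^{2\delta}e^{-\delta\beta Z_{i-1}/2};A_j\big].$$
Split according to $Z_{i-1}\in[z,z+1]$, for integers $z\geq0$.

By Lemma 2, the first $i-1$ steps contribute at most $C(1+z)^2i^{-3/2}$. There is an extra factor $(1+\ell_j)^2$ when $j/2<i-1\le2j/3$, because the barrier may then drop during their last quarter. Given the first $i$ steps, the remaining ones contribute at most
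$$C\big(1+z+|S_i-S_{i-1}|\big)(1+j-i)^{-3/2}.$$
Integrate the $i$th step using (3.5), and sum over $z$. This gives
$$w_i\le C\,i^{-3/2}(1+j-i)^{-3/2}\Big(1+\ell_j^2\,1_{\{j/2<i-1\le2j/3\}}\Big).$$

Lemma 2 also gives $\mathbf Q_\kappa(A_j)\le Cj^{-3/2}$. Therefore
$$\mathbf Q_\kappa[\mathcal R_j^\delta;A_j]\le\mathbf Q_\kappa(A_j)+\sum_iw_i\le Cj^{-3/2}.$$
For large $\Lambda$, the lemma follows from (9.12) and Markov's inequality. ∎

## 10. Notation

*Trees and operators*

- $\mathbb T_n$, $\mathcal T_n$: the Cayley tree and the rooted $K$-ary tree.
- $\omega_x=E-V_x$, with density $\rho$.
- $I_q(x)$: the eigenvector moments; see (4.1).
- $X_u$, $W_u$: the real Green function and its normalized derivative; see (1.4).

*Exponents*

- $\mu$, $g$: the fixed point of $\Phi$, and $\rho*\mu^{*(K-1)}$.
- $\lambda(s)$, $\psi(s)$: the spectral radius of $L_s$, and $\log(K\lambda(s))$.
- $\beta$, $v$, $D$: the minimizer and the minimum of $\psi(s)/s$, and $v/\log K$.
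- $\mathcal N_n$, $M_n(p)$: the typical size of $W_n$ and the order of its $p$th moment.

*Spine*

- $\mathcal V(u)$, $S(u)$: the position of $u$, before and after centring.
- $\eta_i$, $U_i$, $\Xi_i$: the chain, its inputs and its additive functional.
- $\mathbf Q^{(s)}$: the tilted law (3.4), with $\mathbf Q=\mathbf Q^{(1-\beta)}$.
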